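# Conformal Dimension of Self-Affine Sets, the Rauzy Gasket and Anosov Limit Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A metric space is minimal for conformal dimension if no quasisymmetric map lowers its Hausdorff dimension. We prove that the Rauzy gasket is minimal. So is the limit set of every Zariski dense Anosov subgroup of $SL_3(\mathbb R)$, provided its dimension exceeds one. Under the same dimension assumption we prove minimality of every strongly irreducible, proximal planar self-affine set with algebraic coefficients and the strong open set condition. The main step produces long chains of cylinders with small gaps, and requires no information about projections.

## 1. Introduction

A homeomorphism $f\colon X\to Y$ of metric spaces is *quasisymmetric* if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$\frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\le \eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)$$
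for all distinct $x,y,z\in X$. Such maps control only ratios of distances, and they can change Hausdorff dimension.

### 1.1. Conformal dimension

Pansu's *conformal dimension* $\dim_C X$ is the infimum of $\dim_H f(X)$ over all quasisymmetric maps $f$; see [Pan89, MT10]. We call $X$ *minimal* if $\dim_CX=\dim_HX$. Kovalev [Kov06] proved that $\dim_H X<1$ implies $\dim_CX=0$.

For self-affine sets, much is known about the analogous invariant defined by Assouad dimension. Mackay [Mac11] showed that Bedford–McMullen carpets either are minimal in that sense or have conformal Assouad dimension zero, and he asked how general this dichotomy is. It was extended in [KOR18, BKR21]. Anttila and Rutar [AR24] proved it for all weakly dominated, irreducible planar systems. These results use weak tangents, which give no lower bound for $\dim_C$.

The problem of finding $\dim_C$ has remained largely open; see the survey [Tys26]. Binder, Hakobyan and Li [BHL25] proved minimality of Bedford–McMullen sets with uniform fibers. We know of no published computation for a strongly irreducible, non-conformal system of dimension strictly between $1$ and $2$.

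### 1.2. Main results

Let $\Lambda$ be the attractor of finitely many invertible affine contractions $x\mapsto A_ix+a_i$ of $\mathbb R^2$. The system is *strongly irreducible* if the $A_i$ preserve no finite nonempty set of directions. It is *proximal* if some product of the $A_i$ has eigenvalues of different moduli. The *strong open set condition* asks for an open set $O$ meeting $\Lambda$ whose images are pairwise disjoint subsets of $O$. Under these three assumptions, Bárány, Hochman and Rapaport [BHR19] identified $\dim_H\Lambda$ with the affinity dimension.

**Theorem 1.1.** *Suppose that the system is strongly irreducible and proximal, satisfies the strong open set condition, and has $\dim_H\Lambda>1$. Assume one of the following:*

*(a) all entries of the $A_i$ and $a_i$ are algebraic;*

*(b) there is a nonempty compact set $Y$ of directions such that the sets $A_i^{-1}Y$ are pairwise disjoint subsets of $Y$.*

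*Then $\Lambda$ is minimal for conformal dimension.*

Our projective results need no assumption like (a) or (b). Let $G_i$, $i=1,2,3$, be obtained from the $3\times3$ identity matrix by filling the $i$-th row with ones. Let $\Delta\subset\mathbb P^2$ be the triangle of nonnegative vectors. The *Rauzy gasket* is
$$\mathcal R=\bigcap_n\bigcup_{i_1,\dots,i_n}G_{i_1}\cdots G_{i_n}\Delta .$$
Its Hausdorff dimension was determined in [LPX23, JLPX23] and [Jur23], and is at least $3/2$.

**Theorem 1.2.** *The Rauzy gasket is minimal for conformal dimension.*

In contrast, the Sierpiński gasket, which is homeomorphic to $\mathcal R$, has conformal dimension $1$ [TW06].

Write $\sigma_1\ge\sigma_2\ge\sigma_3$ for singular values. A finitely generated group $\Gamma<SL_3(\mathbb R)$ is *Anosov* if $\sigma_1(g)/\sigma_2(g)$ grows at least exponentially in the word length of $g$. Its limit set is the closure in $\mathbb P^2$ of the attracting fixed points of its elements.

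**Theorem 1.3.** *Let $\Lambda$ be the limit set of a Zariski dense Anosov subgroup of $SL_3(\mathbb R)$. If $\dim_H\Lambda>1$, then $\Lambda$ is minimal for conformal dimension.*

For example, take a small Zariski dense deformation of a cocompact surface group in $SL_2(\mathbb R)\subset SL_3(\mathbb R)$. Its limit set is a Jordan curve of dimension close to $3/2$ [LPX23], and Theorem 1.3 shows that this curve is minimal.

### 1.3. Lower bounds without curves

The classical lower bounds for $\dim_C$ use families of curves [MT10]. Hakobyan [Hak10] and Binder, Hakobyan and Li [BHL25] replace curves by families of Cantor sets whose relative gaps tend to zero. In Section 3 we use their device of distributing mass according to the diameters of images.

In our setting a deep cylinder resembles a projection of the whole set, and we have no control of its gaps. Even positive length of the projections would not control them, since a set of positive length can have conformal dimension zero [Tuk89, Kov06]. We therefore fill the gaps of one cylinder with other cylinders.

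Exponential separation lets us arrange many overlapping cylinders into combinatorial cubes, whose edges are approximate translations. We do this on many time scales at once. At a fixed positive proportion of scales, many edges then have comparable size, and monotone paths in the cubes form long chains with small gaps. Each application of this argument reduces the possible loss of dimension by a fixed factor.

Accumulating small perturbations at a common scale is an idea from Hochman's work [Hoc14] and from the variance summation method of Kittle and Kogler [KK25]. Those arguments concern typical points of a measure. We need a conclusion along every branch of our construction, since a quasisymmetry can concentrate length on atypical branches.

### 1.4. Structure of the paper

Section 2 introduces thin systems. Section 3 states a general lower bound for their conformal dimension and reduces it to a statement on the line, which is proved in Section 4. Section 5 deduces Theorems 1.1–1.3. Section 6 lists what remains open.

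## 2. Preliminaries

### 2.1. Notation and definitions

The symbols $\lesssim,\gtrsim,\asymp$ denote inequalities up to multiplicative constants. We put $I(x,r)=[x-r,x+r]$. Two words are *incomparable* if neither is a prefix of the other. For $g\in GL_3(\mathbb R)$ let
$$d(g)=\frac{\sigma_2(g)}{\sigma_1(g)}=\frac{|\det g|\,\|g^{-1}\|}{\|g\|^2},\qquad \tau(g)=\frac{\sigma_3(g)}{\sigma_1(g)}=\frac1{\|g\|\,\|g^{-1}\|}.$$

### 2.2. Quasisymmetries and measures

If $f$ is $\eta$-quasisymmetric and $A\subset B$ have finite positive diameters, then [Hei01, Proposition 10.8]
$$\operatorname{diam}f(B)\le 2\eta\left(\frac{\operatorname{diam}B}{\operatorname{diam}A}\right)\operatorname{diam}f(A).\tag{2.1}$$
We also use the mass distribution principle. If a compact metric space carries a probability measure $\mu$ with $\limsup_{r\to0}r^{-\alpha}\mu(B(x,r))<\infty$ almost everywhere, then its Hausdorff dimension is at least $\alpha$.

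### 2.3. Thin systems

Let $\mathcal A$ be an alphabet of $q$ letters, with a matrix $g_e\in GL_3(\mathbb R)$ for each $e\in\mathcal A$. For $w=e_1\cdots e_k$, put $g_w=g_{e_1}\cdots g_{e_k}$, $d_w=d(g_w)$ and $\tau_w=\tau(g_w)$. Let $\phi_w$ be the projective map defined by $g_w$.

Fix a closed disc $U$ in an affine chart of $\mathbb P^2$, and a linear function $\pi$ of norm one on that chart. For functions on $U$, write $\|\cdot\|$ for the supremum norm and $\operatorname{osc}$ for the oscillation. Put
$$\pi_w=\pi\circ\phi_w,\qquad r_w=\operatorname{osc}\pi_w.$$

**Definition 2.1.** These data form a *thin system* if:

- (T1) Each $\phi_e$ is a contraction from $2U$ into $U$. The attractor $X$ lies on no conic, degenerate or not, and the sets $\phi_e(X)$ are pairwise disjoint.
- (T2) $d_{wv}\asymp d_wd_v$, and $\tau_w/d_w\to0$ as $|w|\to\infty$.
- (T3) $r_w\asymp d_w$.

Put $X_w=\phi_w(X)$, and place the origin at the center of $U$. Then
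$$\phi_w(x)=\phi_w(0)+B_wx/\lambda_w(x),\tag{2.2}$$
where $B_w$ is linear, $\lambda_w$ is affine and $\lambda_w(0)=1$. Since $\lambda_w$ has no zero in $2U$, we have $1/2\le\lambda_w\le3/2$ on $U$. The maps $x/\lambda_w(x)$ thus form a precompact family of projective embeddings of $U$, and the singular values of $B_w$ are comparable to $d_w$ and $\tau_w$. Consequently
$$\operatorname{diam}X_w\asymp\operatorname{diam}\phi_w(U)\asymp d_w,\qquad \operatorname{dist}(X_{we},X_{we'})\gtrsim\tau_w\quad(e\ne e'),\tag{2.3}$$
and $1+|\log d_w|\asymp1+|w|$. Moreover, $\phi_w(U)$ lies in a strip of width $O(\tau_w)$. For long words, (T2) and (T3) therefore give
$$|x-y|\lesssim|\pi x-\pi y|+\tau_w\qquad(x,y\in X_w).\tag{2.4}$$

Fix $x_1,\dots,x_6\in X$ on no conic. A function $G=\pi_w-\pi_{w'}+\text{const}$ is a polynomial of degree at most two divided by $\lambda_w\lambda_{w'}$. Hence
$$\operatorname{Lip}(G)\lesssim\|G\|\asymp\max_k|G(x_k)|,\qquad \operatorname{osc}(G\circ\phi_z)\lesssim d_z\operatorname{osc}G.\tag{2.5}$$
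Taking small cylinders around the $x_k$, we obtain words $y_1,\dots,y_6$ and $c_0\in(0,1)$ with the following property. For each such $G$, there are an index $k$ and a sign for which
$$\pm G\circ\phi_{y_k}\ge c_0\|G\|\quad\text{on }U.\tag{2.6}$$

**Definition 2.2.** Given an integer $K\ge1$, call a word $w$ *$t$-separating* if
$$\|\pi_{wv}-\pi_{wv'}\|\ge t^Kr_w$$
for all distinct $v,v'$ of equal length with $d_v,d_{v'}\ge t^2$.

The system is *separated* if there are integers $K\ge1$ and $K_1\ge2$ such that, for all small $t$, every word $w$ satisfies one of the following:

1. $w$ is $t$-separating.
2. There is a letter $e$, called an *escape letter*, such that $wz$ is $t$-separating whenever $z$ begins with $e$ and $t^{K_1+1}\le d_z\le t^{K_1-1}$.

## 3. Conformal dimension and stacks

**Theorem 3.1.** *Let $X$ be the attractor of a separated thin system. Suppose that $\beta_*>0$ and $\gamma\ge1$ satisfy*
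$$d_w^{1+\beta_*}\gtrsim q^{-|w|},\qquad \tau_w\gtrsim d_w^\gamma$$
*for all words $w$. Then $\dim_CX\ge1+\beta_*/\gamma$.*

We keep these assumptions throughout Sections 3 and 4.

### 3.1. Stacks and refinements

Fix $D\ge2$. Given a word $o$, let $E=\pi(X_o)$. A *$D$-length* on $E$ is a monotone function $\rho$ from compact intervals to $[0,\infty)$ such that, writing $\rho(x,r)=\rho(I(x,r))$,

- (L1) $\rho(I\cup I')\le\rho(I)+\rho(I')$ if $I\cap I'\cap E\ne\emptyset$;
- (L2) $\rho(x,2r)\le D\rho(x,r)$ for $x\in E$ and $r>0$.

An *$R$-stack at $(x,r)$*, where $x\in E$, is a nonempty finite set $P$ of pairwise incomparable words beginning with $o$, such that
$$r_w\ge r/R,\qquad \pi_w(U)\subset I(x,Rr)\qquad(w\in P).$$
Each word carries a positive weight, which its extensions inherit. The total weight is the *mass* $|P|$. We fix a large constant $R$ depending only on the system, and put $t_0=1/(4R)$.

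Let $P$ be a $2R$-stack at $(x,r)$, and let $0<t\le t_0$. A *$t$-refinement* of $P$ is a nonempty family of $R$-stacks $P_i$ at $(x_i,tr)$, consisting of extensions of words of $P$, with
$$|x_i-x_j|\ge10Rtr\qquad(i\ne j).$$
All the $x_i$ lie in $I(x,3Rr)$. Thus a refinement has $O(1/t)$ members, and refining its members to a common smaller scale gives another refinement.

We say that $\mathcal P(\kappa,\beta)$ holds if there is $c>0$ such that, for all $o$, $\rho$, $P$ and $t$ as above, some $t$-refinement satisfies
$$|P_i|\ge ct^{-\beta}|P|\ \text{ for all }i,\qquad \sum_i\rho(x_i,tr)\ge ct^\kappa\rho(x,r).\tag{3.1}$$

**Theorem 3.2.** *For every $D$, the property $\mathcal P(\kappa,\beta)$ holds for all $\kappa>0$ and $\beta<\beta_*$.*

### 3.2. Proof of Theorem 3.1, assuming Theorem 3.2

Let $f$ be a quasisymmetry on $X$, and put $\ell(w)=\operatorname{diam}f(X_w)$. For a long word $w$ define
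$$S_w(I)=\{y\in X_w:\operatorname{dist}(\pi y,I)\le\tau_w\},\qquad \rho_w(I)=\operatorname{diam}f(S_w(I)).$$
By (2.3) and (2.4),
$$\operatorname{diam}S_w(I(x,r))\asymp\min\{r+\tau_w,d_w\}\qquad(x\in\pi(X_w)).\tag{3.2}$$
By (2.1), $\rho_w$ is a $D$-length on $\pi(X_w)$, with $D$ independent of $w$.

Choose a small $\epsilon>0$ and then a sufficiently small $t$. Choose $o$ so long that every word $w$ beginning with $o$ satisfies (2.4) and $\tau_w\le tr_w/(2R)$. Normalize $\ell(o)=1$, and put
$$\varrho_k=t^kr_o,\qquad n=\lceil t^{-\beta_*+2\epsilon}\rceil.$$

We build a tree rooted at $o$ whose words of generation $k$ satisfy $\varrho_k/R\le r_w\le2R\varrho_k$. Such a word, with weight one, is a $2R$-stack at $(x,\varrho_k)$ for any $x\in\pi(X_w)$. Refine it using $\rho_w$ and $\mathcal P(\epsilon,\beta_*-\epsilon)$. From each member $P_i$ of this $t$-refinement, select exactly $n$ words as children of $w$.

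There are at most $nt^{-1-\epsilon}$ children. By (2.1) and (3.2), we have $\rho_w(x,\varrho_k)\gtrsim\ell(w)$, and $\ell(u)\gtrsim\rho_w(x_i,\varrho_{k+1})$ for $u\in P_i$. The constants do not depend on $t$, so
$$\sum_{u\text{ child of }w}\ell(u)\ge nt^{2\epsilon}\ell(w).$$
Give $o$ mass one, and divide the mass of each word among its children in proportion to $\ell$. The resulting measure on $X$ satisfies
$$\mu(X_w)\le n^{-k}t^{-2\epsilon k}\ell(w)\tag{3.3}$$
in generation $k$.

The words of generation $k$ with $\ell(w)<t^{(1+4\epsilon)k}$ have total measure at most $t^{\epsilon k}$. Write $\ell_k(x)=\ell(w)$ for the word of generation $k$ with $x\in X_w$. By Borel–Cantelli, almost every $x$ satisfies
$$\ell_k(x)\ge t^{(1+4\epsilon)k}\quad\text{for all large }k.\tag{3.4}$$

From now on constants may depend on $t$. Consider the words of generation $k$ whose cylinders meet $B(x,\varrho_k)$. By (2.3), distinct cylinders of generation $l$ are at distance $\gtrsim\varrho_l^\gamma$. So these words have a common ancestor of generation $l=k/\gamma-O(1)$. At each later generation, the ball meets children from only one member of any given refinement. Hence there are at most $n^{k-l}$ such words.

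Each of them has $\ell(w)\lesssim\ell_k(x)$ by (2.1). Put $\alpha=(\beta_*-2\epsilon)/\gamma-2\epsilon>0$. Then (3.3) and (3.4) give
$$\mu(B(x,\varrho_k))\lesssim t^{\alpha k}\ell_k(x)\le\ell_k(x)^{1+\alpha/(1+4\epsilon)}.$$
By quasisymmetry, $f(X\cap B(x,\varrho_k))$ contains a ball about $f(x)$ of radius $\gtrsim\ell_k(x)$. Also $\ell_{k+1}(x)\asymp\ell_k(x)\to0$. The mass distribution principle yields $\dim_Hf(X)\ge1+\alpha/(1+4\epsilon)$. Let $\epsilon\to0$. ∎

## 4. Proof of Theorem 3.2

### 4.1. Elementary refinements

For $\delta<r_w$, consider the minimal extensions $wv$ with $r_{wv}\le\delta$. They satisfy $r_{wv}\asymp\delta$ and $\sum_vq^{-|v|}=1$. Since $q^{-|v|}\lesssim d_v^{1+\beta_*}$, their number is
$$\gtrsim(r_w/\delta)^{1+\beta_*}.\tag{4.1}$$

**Lemma 4.1.** *(a) The property $\mathcal P(\log_2D,\beta_*)$ holds. For small $t$, its conclusion also holds after a word from $\mathcal A\cup\{y_1,\dots,y_6\}$ has been appended to each word of the stack.*

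*(b) If (3.1) can always be achieved with $c=1$ for one fixed ratio $t_1\le t_0$, then $\mathcal P(\kappa,\beta)$ holds.*

*Proof.* For (a), take all minimal extensions with $r_{wv}\le tr$. Their mass is $\gtrsim t^{-1-\beta_*}|P|$. Cover $I(x,2Rr)$ by $O(1/t)$ intervals of length $tr$. One of these meets $\pi(X_{wv})$ for a family of extensions of mass $\gtrsim t^{-\beta_*}|P|$. This family is an $R$-stack, and (L2) gives the length estimate.

For (b), write $t=t_1^kt'$ with $t_1t_0<t'\le t_0$. Refine $k$ times with ratio $t_1$, and then apply (a). ∎

### 4.2. Chains

Put $L=32/c_0$. An *$(M,\delta)$-chain* consists of words $w^0,\dots,w^M$ of equal weight such that
$$\delta\le\pi_{w^{j+1}}-\pi_{w^j}\le L\delta\quad\text{on }U.$$
Chains improve the length estimate in (3.1) by a factor $M^\kappa$.

**Lemma 4.2.** *Assume $\mathcal P(\kappa,\beta)$, with $\beta\le\beta_*$. Let $P$ be a $2R$-stack at $(x,r)$ which is a disjoint union of $(M,\delta)$-chains. Suppose that $M$ is sufficiently large, $LM\delta\le r/(8R)$ and $tr\le t_0\delta$. Then some $t$-refinement satisfies*
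$$|P_i|\gtrsim t^{-\beta}|P|,\qquad \sum_i\rho(x_i,tr)\gtrsim M^\kappa t^\kappa\rho(x,r).$$

*Proof.* Apply $\mathcal P(\kappa,\beta)$ to the stack of first words $w^0$, refining to the scale $r'=M\delta/(3R)$. Let $P'$ be a resulting stack, at $(x',r')$.

For each $w^0z\in P'$ take all minimal extensions with $r_{w^0zv}\le\delta$. By (4.1), there are $\gtrsim M^{1+\beta_*}$ of them. Since $\|\pi_{w^j}-\pi_{w^0}\|\le r_{w^0}/4$, properties (T2) and (T3) give $r_{w^jzv}\asymp\delta$ for all $j$, with constants independent of $R$.

The numbers $\pi_{w^jzv}(0)$ increase in steps of at most $L\delta$. The first is at most $x'+Rr'$, and the last is at least $x'+2Rr'$. So for each
$$y\in[x'+Rr',x'+2Rr']$$
and each extension $w^0zv$, we can choose $j$ with $|\pi_{w^jzv}(0)-y|\le L\delta$. As $R$ is large, the chosen words form an $R$-stack at $(y',\delta)$, where $y'\in E$ and $|y'-y|\le R\delta/2$. Its mass is
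$$\gtrsim M^{1+\beta_*}|P'|\gtrsim M^{\beta_*}(r/r')^\beta|P|\gtrsim(r/\delta)^\beta|P|.$$

Let $y$ run through a grid of spacing $12R\delta$ in this interval. Consecutive centers $y'$ are at most $13R\delta$ apart. By (L1) and (L2),
$$\sum_y\rho(y',\delta)\gtrsim\rho\Big(\bigcup_yI(y',13R\delta)\Big)\gtrsim\rho(x',r').$$
For the last inequality, note that the union contains an interval of radius $r'/4$ about a middle center.

Doing this for every $P'$ gives a $(\delta/r)$-refinement of $P$ of total length $\gtrsim(r'/r)^\kappa\rho(x,r)$. Finally, apply $\mathcal P(\kappa,\beta)$ from scale $\delta$ to scale $tr$. ∎

### 4.3. Cubes

A *cube* is a family of distinct words $(w_\omega)_{\omega\in\{0,1\}^h}$, $h\ge0$, with the following structure. Each coordinate $l$ has a *scale* $\delta_l\in2^{\mathbb Z}$, and
$$\delta_l\le\pi_{w_{\omega'}}-\pi_{w_\omega}\le L\delta_l\quad\text{on }U$$
whenever $\omega'$ arises from $\omega$ by changing coordinate $l$ from $0$ to $1$. The cube is *robust* if the bounds can be replaced by $2\delta_l$ and $L\delta_l/2$. Faces of cubes are cubes. Appending the same word to all vertices of a cube gives a cube with the same scales.

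The next proof is a weighted form of Pajor's counting argument for the Sauer–Shelah lemma [Paj85].

**Lemma 4.3.** *There is a constant $C$ such that the following holds for all large integers $b$, all integers $n,h\ge1$, and all $s>0$. Let $W$ be a finite set of words with*
$$b^{-n}s\le\|\pi_w-\pi_{w'}\|\le s\quad(w\ne w'),\qquad \#W>(C\log b)^{n+1}b^{108h}.$$
*Then, for some $W'\subset W$ and some $k$, the set $W'y_k$ is a robust cube of dimension $h$. Its scales lie in $[b^{-n-1}s,s]$ and satisfy $\delta_{l+1}\le\delta_l/b$.*

*Proof.* Represent $w$ by $(\pi_w(x_1),\dots,\pi_w(x_6))\in\mathbb R^6$. Take nested grids of mesh $2sb^{-i}$, with depths $0\le i\le n+1$, such that $W$ lies in one cell of depth zero. By (2.5), a cell of depth $n+1$ contains at most one word.

Fix a large constant integer $\nu$. Keeping a proportion at least $\nu^{-6(n+1)}$ of $W$, we can assume that at each depth the occupied cells have indices congruent modulo $\nu$.

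Consider two occupied cells of depth $i$ with the same parent. Choose a word in each, and let $G$ be the difference of their functions. By (2.5), other choices change $G$ by $O(\|G\|/\nu)$. Take $k$ from (2.6), and a power of two $\delta\in(c_0\|G\|/8,c_0\|G\|/4]$. After ordering the two cells,
$$2\delta\le\pi_{w'y_k}-\pi_{wy_k}\le L\delta/2\tag{4.2}$$
for every $w$ in the first and $w'$ in the second. Give this pair of cells the label $(i,\delta,k)$. Since $sb^{-i}\lesssim\delta\lesssim sb^{1-i}$, there are $O(\log b)$ possible labels at each depth.

Consider a list $\mathbf t$ of labels with strictly increasing depths. Say that it is *realized* in a cell of smaller depth if that cell contains words indexed by $\{0,1\}^{|\mathbf t|}$ with this property: two words whose indices first differ at position $l$ satisfy (4.2) for the $l$-th label, where $w$ is the word with digit $0$ there. The empty list is realized in every occupied cell. We claim that
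$$\#\{\text{words in a cell}\}\le\sum_{\mathbf t\text{ realized in the cell}}b^{6|\mathbf t|}.$$

This is clear at the last depth. For the inductive step, sum over the at most $b^6$ children of a cell. A list realized in exactly one child is counted once, and is realized in the parent. A list realized in several children contributes at most $b^{6(|\mathbf t|+1)}$. Prefixing the label of two of those children gives a list of exactly that weight, realized in the parent and in no child. This proves the claim.

There are at most $(C'\log b)^{n+1}$ lists. For large $C$, some realized list therefore has length at least $18h$. At least $3h$ of its labels share the same $k$. Keep $h$ of these, with depths at least three apart, and fix all other coordinates. This gives the required cube. ∎

### 4.4. Improving the exponent

**Proposition 4.4.** *There is $c_*\in(0,1)$, depending only on the system, such that*
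$$\mathcal P(\kappa,\beta)\implies\mathcal P((1-c_*)\kappa,\beta')$$
*whenever $\kappa>0$ and $\beta_*/2<\beta'<\beta\le\beta_*$.*

*Proof.* Put $K_2=K+K_1+3$ and $a=\min\{1,\beta_*/(2000K_2)\}$. Let $b$ be a large integer, and set
$$J=\lfloor b^{1/2}\rfloor,\qquad M=\lceil b^{1/5}\rceil.$$
Implicit constants below do not depend on $b$ or on the $T_j$.

Choose integers $T_1<\dots<T_J$, with $T_1$ large, and put $h_j=\lfloor\beta_*T_j/1000\rfloor$. We require that $K_2T_j$ divide $T_{j+1}$ and that $h_{j+1}\ge4KT_j$. Note that $h_j\ge aK_2T_j$. Put $N=K_2T_J$.

Given a $2R$-stack $P$ at $(x,r)$, write $s_m=b^{-m}r$. We construct a $b^{-N}$-refinement by a branching procedure running from time $0$ to time $N$.

**Step 1: States and moves.** A *state at time $m$* is a $2R$-stack at scale $s_m$, partitioned into cubes on each of which the weight is constant. Every coordinate of a cube has a *level* in $\{1,\dots,J\}$. We maintain two properties.

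- (I1) All scales are at most $s_{m+1}$. Within a cube, any two coordinates of the same level have scales differing by a factor at least $b$.
- (I2) If $w,w'$ are joined by an edge of level $j$, then $\operatorname{osc}(\pi_{wz}-\pi_{w'z})\le b^{2-h_j}r_{wz}$ for every word $z$.

At time zero the cubes are the single words of $P$. By (I1), any two vertices of a cube satisfy
$$\|\pi_w-\pi_{w'}\|\le2JLs_{m+1}\le s_m/(4R).\tag{4.3}$$

To *move* from time $m$ to time $m'$, cut every cube into faces by fixing, in all possible ways, the coordinates of scale greater than $s_{m'+1}$. The *leader* of a face is the vertex whose free coordinates are all zero. Give each leader the total weight of its face, and refine the stack of leaders, or part of it, to scale $s_{m'}$.

In each resulting stack, replace every extension $wz$ of a leader by the cube $\Pi z$, where $\Pi$ is the face led by $w$, with its original weights. This preserves mass. By (4.3) at time $m'$, each resulting stack is a state.

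We use three kinds of move.

| Move | Duration | Refinement | Factor for mass | Factor for total length |
|---|---|---|---|---|
| forced | $1$ | Lemma 4.1(a) | $\gtrsim b^{\beta_*}$ | $\gtrsim b^{-\log_2D}$ |
| plain | $1$ | $\mathcal P(\kappa,\beta)$ | $\gtrsim b^\beta$ | $\gtrsim b^{-\kappa}$ |
| chain | $3$ | Lemma 4.2 | $\gtrsim b^{3\beta}$ | $\gtrsim b^{-3\kappa+\kappa/5}$ |

Before a move we may discard cubes or faces. We will check inductively that a proportion $\gtrsim1/\log b$ of the mass is always kept. Thus, including these discards,
$$\text{a move from $m$ to $m'$ multiplies mass by at least }b^{\beta'(m'-m)}\text{ on every branch}.\tag{4.4}$$

**Step 2: Creating coordinates.** Fix a level $j$, and write $T=T_j$ and $t=b^{-T}$. Divide $[0,N]$ into *cycles* of duration $K_2T$. In a cycle starting at $m_0$, *mark* the times
$$m_0+T,\quad m_0+2T,\quad m_0+(K_1+1)T,\quad m_0+(K_1+2)T.$$
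Marked times of a higher level are endpoints of cycles of level $j$. So marked times of different levels are distinct, and their total number is at most $N/T_1$. No move will pass over a marked time.

We create coordinates of level $j$ once in each cycle, and will see that they disappear by its end. Hence at time $m_0+T$ only levels greater than $j$ are present. Call the cubes at this time *old*, and choose a reference vertex in each.

- Suppose that the cubes with $t$-separating reference vertex carry at least half the mass. Keep only these, and put $m_1=m_0+T$.
- Otherwise keep only the other cubes. Append to each an escape letter of its reference vertex, make a forced move, and put $m_1=m_0+(K_1+1)T$.

The new coordinates are created at time $m_2=m_1+T$. Cut the old cubes into faces $\Pi$ by fixing their coordinates of scale greater than $s_{m_2+1}$.

Up to time $m_2$, any current cube containing $wz$ for some $w\in\Pi$ contains all of $\Pi z$. Indeed, moves and discards preserve this property. So does the creation of lower-level coordinates, described next, which only joins existing cubes, appends words and cuts along new coordinates.

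The stack at time $m_2$ is therefore a disjoint union of sets $\Pi zV$, where the sets $\Pi z$ are disjoint subsets of the stack at time $m_1$, and $V=V(\Pi,z)$ is a set of words.

Fix one of these sets. Let $w$ be the reference vertex of the old cube containing $\Pi$, and put $u=wz$. In the first case above, $z$ is empty. In the second, $z$ begins with the escape letter and $d_z\asymp t^{K_1}$. In both cases $u$ is $t$-separating, and $r_u\asymp s_{m_1}$.

An old cube has at most $h_l$ coordinates of level $l$. Summing (I2) along edges gives, for $u'\in\Pi z$,
$$\operatorname{osc}(\pi_u-\pi_{u'})\le Cs_{m_1}\sum_{l>j}h_lb^{2-h_l}\le t^{2K}s_{m_1}.$$
Hence, for arbitrary words $v,v'$,
$$\|(\pi_{uv'}-\pi_{uv})-(\pi_{u'v'}-\pi_{u'v})\|\le t^{2K}s_{m_1}.\tag{4.5}$$

Every $v\in V$ has $d_v\asymp t$, so only $O(T\log b)$ word lengths occur in $V$. For distinct $v,v'\in V$ of equal length, separation and (4.5) give
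$$b^{-KT}s_{m_2-1}\le\|\pi_{uv}-\pi_{uv'}\|\le s_{m_2-1}.$$
Apply Lemma 4.3 repeatedly within each length class, with $n=KT$ and $h=2h_j$. This produces disjoint subsets $V'\subset V$, each with a word $y\in\{y_1,\dots,y_6\}$ such that $uV'y$ is a robust cube. The number of unused words is at most
$$O(T\log b)\,(C\log b)^{KT+1}b^{216h_j}\le\tfrac12b^{\beta_*T/2}.$$
By (4.4), mass has grown by a factor at least $b^{\beta'T}$ since time $m_1$. Discarding the unused words for all $(\Pi,z)$ therefore removes at most half the mass.

The new scales are at least $t^Ks_{m_2}\ge t^{2K}s_{m_1}$. By robustness and (4.5), $\Pi zV'y$ is a cube, with the coordinates of both $\Pi$ and $V'$. Cut it into faces by fixing its $h_j$ largest new coordinates. Assign level $j$ to the remaining $h_j$ new coordinates. Their scales lie in
$$[s_{m_2+KT},\,s_{m_2+h_j-1}].\tag{4.6}$$
This gives (I1), and together with (2.5) it gives (I2). It also shows that these coordinates disappear by the end of the cycle. Now make a forced move.

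**Step 3: Using coordinates.** Consider a state at a time $m<N$ when no forced move is prescribed. If $m+1$ or $m+2$ is marked or equals $N$, make a plain move.

Otherwise, call a coordinate *ripe* if its scale lies in $(s_{m+2},s_{m+1}]$. Call a cube *rich* if it has at least $aJ/2$ ripe coordinates. If the rich cubes carry at most half the mass, discard them and make a plain move.

Suppose they carry more than half. There are at most $2\log_2b$ possible ripe scales. So for one of them, say $\delta$, the cubes having at least
$$k=\lceil aJ/(4\log_2b)\rceil$$
coordinates of scale $\delta$ carry a proportion $\gtrsim1/\log b$ of the mass. Keep these cubes, and form their leaders for a move to time $m+3$.

The leaders from one cube have equal weights. They split into $k$-dimensional cubes all of whose scales equal $\delta$. By [BTK51], $\{0,1\}^k$ can be partitioned into $\binom{k}{\lfloor k/2\rfloor}\le2^k/\sqrt k$ monotone edge paths. Cut these paths into $(M,\delta)$-chains. At most $M2^k/\sqrt k\le2^{k-1}$ vertices remain, and we discard them. Since $s_{m+2}<\delta\le s_{m+1}$, Lemma 4.2 applies. Make a chain move.

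**Step 4: Every branch has many chain moves.** Fix a branch and a word in its final stack. Follow the cubes containing the prefixes of this word.

In each cycle of level $j$, these cubes acquire $h_j$ coordinates. Assign each such coordinate the time $m$ for which its scale lies in $(s_{m+2},s_{m+1}]$. By (I1) and (4.6), these times are distinct, follow the creation time, and lie within the cycle. Let $n(m)$ count the coordinates of all levels assigned to $m$. Then
$$n(m)\le J,\qquad \sum_{m<N}n(m)\ge aJN.$$

If a move starts at time $m$, these $n(m)$ coordinates are ripe coordinates of the current cube. That cube was not discarded. So Step 3 gives $n(m)<aJ/2$, except at times covered by chain moves and at $O(N/T_1)$ other times. If the branch has $H$ chain moves, then
$$aJN\le\tfrac12aJN+J\bigl(3H+O(N/T_1)\bigr).$$
For large $T_1$ this gives $H\ge aN/7$.

Along every branch, the product of the length factors is therefore at least
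$$c^N\,b^{-\kappa N}\,b^{\kappa aN/35}\,b^{-(N/T_1)\log_2D}\ge b^{-(1-a/40)\kappa N},$$
provided $b$ and $T_1$ are large.

At time $N$ no coordinates remain. The final states are thus $R$-stacks, and they form a $b^{-N}$-refinement of $P$. Backward induction over the branching tree shows that its total length is at least $b^{-(1-a/40)\kappa N}\rho(x,r)$. By (4.4), each member has mass at least $b^{\beta'N}|P|$. Lemma 4.1(b) gives the proposition with $c_*=a/40$. ∎

### 4.5. Conclusion of the proof

Start from $\mathcal P(\log_2D,\beta_*)$ and apply Proposition 4.4 repeatedly. The first exponent tends to zero, while the total decrease of the second can be made arbitrarily small. This proves Theorem 3.2, and hence Theorem 3.1. ∎

## 5. The three classes of sets are minimal

We prove Theorems 1.1–1.3 together. Let $\Lambda$ be the set in question, and $\Gamma\subset GL_3(\mathbb R)$ the corresponding semigroup or group. Affine maps are represented by the matrices $\left(\begin{smallmatrix}A&a\\0&1\end{smallmatrix}\right)$.

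We use the known upper bounds for Hausdorff dimension, in the form
$$\sum_{g\in\Gamma}d(g)\tau(g)^{s-1}=\infty\qquad(1<s<\dim_H\Lambda).\tag{5.1}$$
See [Fal88] for affine systems, [PSW23] for Anosov groups, and [LPX23, Theorem 1.4] for the Rauzy gasket. Fix such an $s$. It suffices to prove $\dim_C\Lambda\ge s$.

In the projective cases $\Gamma$ is Zariski dense in $SL_3$. For the gasket this holds because the nilpotent matrices $G_i-I$ generate $\mathfrak{sl}_3$. In the affine case, strong irreducibility and proximality make the linear parts Zariski dense in $PGL_2$.

Both groups are irreducible varieties. So one element of $\Gamma$, or of any $\Gamma g$, can avoid finitely many proper algebraic subsets, even if these are defined over different extension fields. We call such an element *generic*.

### 5.1. Constructing a thin subsystem

We multiply by fixed elements to obtain domination, as in [AMS95]. Related subsystems are constructed in [MS19, JLPX23].

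Sort $\Gamma$ by the dyadic sizes of $d$ and $\tau$, and in the Anosov case also by word length. The classes are finite, and $O(i^2)$ of them have $\tau\asymp2^{-i}$. Applying (5.1) with a slightly larger exponent, we find sets $W_n\subset\Gamma$ on which $d\asymp d^{(n)}$ and $\tau\asymp\tau^{(n)}\to0$, with
$$\#W_n\,d^{(n)}(\tau^{(n)})^{s-1}\to\infty.\tag{5.2}$$
By compactness and a diagonal argument, we may pass to subsets, keeping (5.2), so that
$$g/\|g\|\to M_+,\qquad g^{-1}/\|g^{-1}\|\to M_-$$
uniformly for $g\in W_n$.

We may assume that $M_\pm$ have rank one. For Anosov groups this is automatic. In the other cases, take $h\in\Gamma$ with three distinct positive eigenvalues: $G_1G_2$, or the square of a proximal affine element. Replace $W_n$ by $W_ngh^{k_n}$, with $g$ generic and $k_n\to\infty$ slowly enough to keep (5.2). Thus
$$d^{(n)}\to0,\qquad \tau^{(n)}/d^{(n)}\to0,\qquad M_+M_-=0.$$

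The point $x_+=\operatorname{im}M_+$ belongs to $\Lambda$, since $\Lambda$ is closed, invariant and not contained in a line. Its orbit lies on no conic: the orbit is dense in $\Lambda$ in the affine case, and Zariski dense otherwise. Choose a finite set $\Xi\subset\Gamma$ such that $\Xi x_+$ lies on no conic. Then choose a generic $g_*\in\Gamma$ with
$$M_+g_*\xi M_+\ne0,\qquad M_-\xi^{-1}g_*^{-1}M_-\ne0\qquad(\xi\in\Xi).\tag{5.3}$$
In the affine case the first condition is automatic, and the second concerns only linear parts. Further requirements on $W_n$, $\Xi$ and $g_*$, to be imposed in that order, appear below. Call the elements of $\Xi W_ng_*$ *candidates*.

Use the affine chart whose line at infinity is $\ker(M_+g_*)$. By (5.3) it contains $\Xi x_+$. Choose a disc $U$ with these points in its interior. The point $p_0=g_*^{-1}\operatorname{im}M_-$ lies at infinity, and we let $\pi$ have kernel direction $p_0$.

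Let $U^*$ be a small disc about $p_0$, in another chart, disjoint from $U$. For large $n$, (5.3) shows that each candidate contracts $2U$ into $U$, and that its inverse maps $2U^*$ into $\frac12U^*$.

In the Anosov case put $Y=\Lambda\cap U^*$. In case (b) of Theorem 1.1, regard the given set $Y$ as a subset of the line at infinity. In both cases $p_0\in Y$, because it is a limit of images of a point of $\Lambda$, respectively $Y$, under inverse candidates.

Two candidates *conflict* if their images of $\Lambda\cap U$ meet. When $Y$ is defined, they also conflict if their inverse images of $Y$ meet.

**Lemma 5.1.** *For a suitable $g_*$, each candidate conflicts with a number of candidates bounded independently of $n$.*

*Proof.* For the gasket let $O$ be the interior of $\Delta$, and in the affine case let $O$ be the given open set. Choose $g_0\in\Gamma$ with $g_0\Lambda\subset O$, taking the positive matrix $G_1G_2G_3$ for the gasket. Require $g_*\in\Gamma g_0^2$.

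Candidates $ug_0$ and $u'g_0$ have disjoint images of $\Lambda$ unless one of $u,u'$ is a prefix of the other, say $u'=uy$. Then $y$ lies in a fixed finite set. In the affine case this follows by comparing determinants. For the gasket, $u$ ends with a positive matrix, so $\|uy\|\gtrsim\|u\|\|y\|$, whereas $\|u'\|\asymp\|u\|$. In case (b), inverse images of $Y$ meet only if one candidate is a suffix of the other, and determinants again give the bound.

An Anosov group is hyperbolic and has an equivariant homeomorphism $\zeta\colon\partial\Gamma\to\Lambda$. Moreover, if $g_k\to x\in\partial\Gamma$, every limit of $g_k/\|g_k\|$ has image $\zeta(x)$; see [BPS19]. The inverse candidates thus converge to $\zeta^{-1}(p_0)\notin\zeta^{-1}(U)$.

So, for a candidate $g$, geodesics from $g^{-1}$ to $\zeta^{-1}(U)$ pass within bounded distance of the identity. Equivalently, rays from the identity to $g\zeta^{-1}(U)$ pass within bounded distance of $g$. All candidates have the same word length up to $O(1)$. Hence candidates with intersecting images are a bounded distance apart. The same argument applies to inverses, with $U^*$ in place of $U$. ∎

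We can now choose an alphabet $\mathcal A$ of $q\gtrsim\#W_n$ candidates without conflicts, containing a letter from each set $\xi W_ng_*$. Its attractor $X$ lies in $\Lambda\cap U$ and has points near every point of $\Xi x_+$. Thus (T1) holds for large $n$.

The representation (2.2), used in each of the two charts, gives
$$\|g_wx\|\asymp\|g_w\|,\qquad \|g_w^{-1}p\|\asymp\|g_w^{-1}\|\tag{5.4}$$
for unit vectors representing $x\in U$ and $p\in U^*$. The constants are independent of $n$. Both norms are therefore multiplicative under concatenation up to a constant, and so are $d_w$ and $\tau_w$. In particular,
$$(d^{(n)}/C)^{|w|}\le d_w\le(Cd^{(n)})^{|w|},\qquad (\tau^{(n)}/C)^{|w|}\le\tau_w\le(C\tau^{(n)})^{|w|}.\tag{5.5}$$
This proves (T2).

Let $p_w$ be a unit vector representing $g_w^{-1}p_0$. The identity $\det(gx,gx',p_0)=\det g\,\det(x,x',g^{-1}p_0)$ and (5.4) give
$$|\pi_w(x)-\pi_w(x')|\asymp d_w|\det(x,x',p_w)|\qquad(x,x'\in U).\tag{5.6}$$
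Taking the supremum over $x,x'$ proves (T3).

### 5.2. Heights

For the gasket put $F=\mathbb Q$ and $V=\mathbb R^3$. In case (a) of Theorem 1.1, let $F\subset\mathbb R$ be the number field generated by the coefficients, and put $V=\mathbb R^2\times\{0\}$. In both cases $p_w\in V$.

Normalize the absolute values of $F$ in the usual way, so that the product formula holds. The height of an $F$-point $p\in\mathbb P(V)$ is $H(p)=\prod_{\mathfrak p}\|p\|_{\mathfrak p}$, using maximum norms.

**Lemma 5.2.** *The subsystem can be chosen so that, for every $F$-point $p\in\mathbb P(V)\cap U^*$, there is a letter $e$ with*
$$H(g_z^{-1}p)\ge2^{|z|}\quad\text{whenever $z$ begins with $e$.}$$

*Proof.* For the gasket, represent $p$ by a primitive integer vector. Each inverse letter preserves primitivity. By (5.4), it at least doubles the norm when $n$ is large.

In the affine case, choose a finite set $S$ of places, including the infinite ones, outside which all $A_i^{\pm1}$ are integral. Write $A_g$ for the linear part of $g$. Pass to further subsets of $W_n$ so that, for each $\mathfrak p\in S$, suitable scalar multiples of $A_g^{-1}$ converge uniformly to a nonzero matrix $N_{\mathfrak p}$. Let $S'$ be the set of places where this limit has rank one.

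For any tuple $(p_{\mathfrak p})\in\prod_{\mathfrak p\in S'}\mathbb P^1(F_{\mathfrak p})$, a generic $\xi$ satisfies $N_{\mathfrak p}A_\xi^{-1}p_{\mathfrak p}\ne0$ for all $\mathfrak p\in S'$. By compactness, finitely many $\xi$ suffice for all tuples, with a uniform lower bound. Include them in $\Xi$. Require also that
$$N_{\mathfrak p}A_\xi^{-1}A_{g_*}^{-1}N_{\mathfrak p}\ne0\qquad(\xi\in\Xi,\ \mathfrak p\in S').\tag{5.7}$$

Given $p$, choose the first letter from $\xi W_ng_*$, where $\xi$ works for $p$ at all places of $S'$. Its inverse multiplies $\|p\|_{\mathfrak p}$ by $\gtrsim\|A_e^{-1}\|_{\mathfrak p}$, and sends $p$ close to $A_{g_*}^{-1}\operatorname{im}N_{\mathfrak p}$. By (5.7), every later inverse letter does the same. At places of $S\setminus S'$, the norm estimate holds for all vectors.

Thus each inverse letter multiplies the height by at least a constant times
$$\prod_{\mathfrak p\in S}\|A_e^{-1}\|_{\mathfrak p}=\prod_{\mathfrak p\in S}\|A_e^{-1}\|_{\mathfrak p}\,|\det A_e|_{\mathfrak p}^{1/2}\gtrsim\bigl(d^{(n)}/\tau^{(n)}\bigr)^{1/2}.$$
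Here every factor in the middle product is bounded below, and the given real place supplies the last term. That term tends to infinity. ∎

### 5.3. The subsystem is separated

Fix a large $n$. Constants may now depend on it. Let $t$ be small, and let $v\ne v'$ have equal length with $d_v,d_{v'}\ge t^2$. Then $|v|=O(\log(1/t))$. Consider the quadratic form
$$Q_p(y)=\det(g_vy,g_{v'}y,p),\qquad y\in\mathbb R^3.$$
By (5.6),
$$\|\pi_{wv}-\pi_{wv'}\|\ge t^{O(1)}r_w\|Q_{p_w}\|.\tag{5.8}$$

**The Anosov case and case (b).** Here $p=p_w\in Y$. The derivative of $Q_p$ at $g_v^{-1}p$ is
$$y\longmapsto\det(g_vy,\,g_{v'}g_v^{-1}p,\,p).$$
Hence $\|Q_p\|\ge t^{O(1)}\operatorname{dist}(g_v^{-1}p,g_{v'}^{-1}p)$, with distance measured in $\mathbb P^2$. The inverse letters are bi-Lipschitz and map $Y$ to disjoint compact subsets of $Y$. Since $v\ne v'$ have equal length, this distance is at least $t^{O(1)}$. So every word is $t$-separating, for a fixed large $K$.

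**The gasket and case (a).** The linear map $p\mapsto Q_p$ on $V$ has kernel of dimension at most one. Indeed, by (T1), $g_vy$ and $g_{v'}y$ are independent for an open set of $y$. For such $y$, the kernel lies in their span. A two-dimensional kernel would therefore contain $g_vy$ for an open set of $y$, which is impossible.

The matrix of this linear map has entries in $F$. Their conjugates and a common denominator are bounded by $t^{-O(1)}$. By Liouville's inequality [BG06], its nonzero minors, and hence its nonzero singular values, are at least $t^{O(1)}$ in absolute value. A nonzero kernel belongs to
$$\mathcal E=\{\text{$F$-points of }\mathbb P(V)\text{ of height at most }t^{-C_1}\},$$
for a fixed $C_1$. It follows from (5.8) that for every $C_2$ there is $K$ such that
$$\operatorname{dist}(p_w,\mathcal E)\ge t^{C_2}\implies w\text{ is $t$-separating}.\tag{5.9}$$

Suppose instead that $p_w$ is within $t^{C_2}$ of some $p\in\mathcal E$. Take the letter $e$ given by Lemma 5.2 for $p$. Let $z$ begin with $e$ and satisfy $t^{K_1+1}\le d_z\le t^{K_1-1}$. If $K_1$ is large in terms of $C_1$, then
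$$t^{-C_1}<H(g_z^{-1}p)\le t^{-C_3},$$
and $g_z^{-1}$ is $t^{-C_3}$-Lipschitz on $\mathbb P^2$, for some $C_3$.

In particular $g_z^{-1}p\notin\mathcal E$, and Liouville's inequality gives $\operatorname{dist}(g_z^{-1}p,\mathcal E)\ge t^{C_4}$. The constants $K_1,C_3,C_4$ do not depend on $C_2$. Taking $C_2=C_3+C_4+1$, we obtain
$$\operatorname{dist}(p_{wz},\mathcal E)\ge t^{C_4}-t^{C_2-C_3}\ge t^{C_2}.$$
By (5.9), $wz$ is $t$-separating. Thus $e$ is an escape letter, and the system is separated.

### 5.4. Proof of Theorems 1.1–1.3

By (5.5), the inequalities in Theorem 3.1 hold with
$$1+\beta_*=\frac{\log q}{\log(C/d^{(n)})},\qquad \gamma=\frac{\log(C/\tau^{(n)})}{\log(1/(Cd^{(n)}))}.$$
By (5.2), $\beta_*>0$ for large $n$, and
$$\frac{\beta_*}{\gamma}=\frac{\log(qd^{(n)}/C)}{\log(C/\tau^{(n)})}\cdot\frac{\log(1/(Cd^{(n)}))}{\log(C/d^{(n)})}\ge s-1-o(1).$$
Since $X\subset\Lambda$, Theorem 3.1 gives $\dim_C\Lambda\ge s$. Letting $s\uparrow\dim_H\Lambda$ completes the proof. ∎

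## 6. Remarks and open problems

Assumptions (a) and (b) of Theorem 1.1 are used only to verify Definition 2.2. We have not verified it for arbitrary real coefficients. The difficulty is that the directions $p_w$ might stay extremely close to directions in which projected cylinders coincide. We expect the conclusion to hold nevertheless.

**Conjecture 6.1.** *Theorem 1.1 holds without assumptions (a) and (b).*

Together with Kovalev's theorem, our results determine the conformal dimension in the classes considered, except when $\dim_H\Lambda=1$. In that case stacks need not grow exponentially, and the creation of cubes in Proposition 4.4 fails.

**Question 6.2.** *Is a strongly irreducible, proximal planar self-affine set with the strong open set condition minimal when its Hausdorff dimension is exactly one?*
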